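\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{\addvspace{12pt}\noindent{\bf Proof:}}{$\Box$\par\addvspace{12pt}}
\title{Mapping Tori of Arbitrary Endomorphisms are Semistable at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
No finitely presented group is known to fail semistability at $\infty$. Since the 1980's, a counterexample has been sought among the finitely presented ascending HNN-extensions of finitely generated groups. Those of bounded depth are semistable. The candidates proposed next have unbounded depth, and are mapping tori of non-injective endomorphisms of finitely presented groups. We show that none of them is a counterexample.

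\medskip

\noindent{\bf Main Theorem.} Let $P$ be a finitely presented group and $\phi:P\to P$ any homomorphism. Then $G=\langle t,P: t^{-1}xt=\phi(x)\rangle$ is semistable at $\infty$. If the image of $P$ in $G$ is 1-ended, then $G$ is simply connected at $\infty$.

\medskip

Consequently, every finitely presented group with non-empty Bieri--Neumann--Strebel--Renz invariant $\Sigma^2$ is semistable at $\infty$. The proof uses $\ell^2$-Betti numbers of random covers and an accessibility argument. We also treat near ascending extensions whose base is not finitely presented:

\medskip

\noindent{\bf Theorem.} A finitely presented HNN-extension of an infinite finitely generated group over a proper subgroup of finite index is 1-ended and semistable at $\infty$.
\end{abstract}

\section{Introduction}

A connected locally finite complex is called {\it semistable at $\infty$} when proper rays that determine the same end are always properly homotopic. It is {\it simply connected at $\infty$} when each compact set $C$ lies in a compact set $D$ such that all loops outside $D$ contract outside $C$. These terms apply to a finitely presented group $G$ through the universal cover of a finite complex with fundamental group $G$. Semistability makes the fundamental group at an end independent of the base ray, and it forces $H^2(G,\mathbb ZG)$ to be free abelian (\S 16.5, \cite{G}). Whether all finitely presented groups are semistable at $\infty$ has been open for more than forty years. Known cases include word hyperbolic groups, 1-relator groups, Artin and Coxeter groups, and CAT(0) cube groups; see the record in \cite{Manual}. One of the oldest results is due to M. Mihalik:

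\begin{theorem}\label{old} (\cite{M85}) An ascending HNN-extension of an infinite finitely presented group $H$ is 1-ended and semistable at $\infty$. It is simply connected at $\infty$ when $H$ is 1-ended.
\end{theorem}

The proof breaks down if $H$ is only finitely generated, and such extensions have long been the suggested source of a counterexample (see \cite{Depth} and \cite{Lamp}). A finitely presented one has a presentation
\begin{equation}\label{pres}
G=\langle t,\mathcal A:\mathcal R,\ t^{-1}xt=\phi(x)\hbox{ for }x\in\mathcal A\rangle,
\end{equation}
where $\mathcal A$ and $\mathcal R\subset F(\mathcal A)$ are finite and $\phi$ is an endomorphism of the free group $F(\mathcal A)$. The relations of the base group arise from two processes. Taking images gives the normal closure $N_0$ of $\bigcup_{i\geq0}\phi^i(\mathcal R)$. Taking preimages gives the ascending chain $N_i=\phi^{-i}(N_0)$, and the base group is $F(\mathcal A)/\bigcup_i N_i$. The presentation has {\it bounded depth} if this chain stabilizes.

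\begin{theorem}\label{depth} (\cite{Depth}) If (\ref{pres}) has bounded depth, then $G$ is semistable at $\infty$.
\end{theorem}

The same paper constructs groups of unbounded depth and puts them forward as candidates for a counterexample.

\begin{example}\label{ex} (\S4, \cite{Depth}) Let $P=\langle\mathcal A:\mathcal R\rangle$ be finitely presented, and let $\phi$ be an endomorphism of $P$ whose powers have strictly increasing kernels. Then (\ref{pres}) has unbounded depth. For instance, $P$ may be any finitely presented group containing $\langle a,b:b^{-1}a^2b=a^3\rangle$, and $\phi$ any endomorphism with $\phi(a)=a^2$ and $\phi(b)=b$.
\end{example}

Earlier results cover such a group if its base is commensurated \cite{CM}, or is 1-ended and itself semistable \cite{M86}. Our main theorem covers all of them.

\begin{theorem}\label{main} {\bf (Main Theorem)} Let $P$ be a finitely presented group, $\phi:P\to P$ any homomorphism, and
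$$G=\langle t,P: t^{-1}xt=\phi(x)\hbox{ for }x\in P\rangle.$$
Then $G$ is semistable at $\infty$. If the image $H$ of $P$ in $G$ is 1-ended, then $G$ is simply connected at $\infty$.
\end{theorem}

Here $H=P/\bigcup_n\ker\phi^n$. The map $\phi$ induces a monomorphism $\bar\phi$ of $H$, and $G$ is the corresponding ascending HNN-extension. In general $H$ is not finitely presented. The groups in the theorem have an intrinsic description in terms of the homotopical invariant $\Sigma^2(G)$ of \cite{Renz}.

\begin{corollary}\label{sigma} If $G$ is finitely presented and $\Sigma^2(G)\neq\emptyset$, then $G$ is semistable at $\infty$ and $H^2(G,\mathbb ZG)$ is free abelian.
\end{corollary}

The heart of the proof is a Noetherian property of graph products. For a simplicial graph $\Lambda$ and a group $\Pi$, let $\Pi_\Lambda$ be the free product of copies $\Pi_i$ of $\Pi$, one for each vertex $i$, modulo the relations saying that the copies at adjacent vertices commute. A group acting on $\Lambda$ acts on $\Pi_\Lambda$ by permuting the copies.

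\begin{theorem}\label{key} Let $P$, $\phi$ and $H$ be as in Theorem \ref{main}, with $H$ infinite. Suppose $H$ acts on a graph $\Lambda$ of bounded valence, freely on vertices, and $\Pi$ is a countable group. If $\psi:P\to\Pi_\Lambda\rtimes H$ is a homomorphism lifting $P\to H$, then $\psi\phi^n$ factors through $H$ for all large $n$.
\end{theorem}

Each element of $\ker(P\to H)$ is killed by some $\psi\phi^n$. The point is that one $n$ works for all of them. We first show that $\psi\phi^n(P)$ eventually acts on a tree with finite edge stabilizers. Otherwise a random cover would have too large a first $\ell^2$-Betti number. We then show that such actions eventually factor through $H$. The upper bound in the first step is the usual semicontinuity argument for $\ell^2$-Betti numbers (compare \cite{Pichot}). The second step draws on Linnell's accessibility theorem \cite{Linnell}, and is analogous to the descending chain condition of Jaligot and Sela for limit groups over free products \cite{JS}.

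In \cite{Near}, Theorem \ref{old} is extended to {\it near ascending} extensions, where the stable letter conjugates a subgroup of finite index, and a combination theorem for finitely presented vertex groups is deduced. When the index exceeds 1, finite presentation of the vertex group is unnecessary.

\begin{theorem}\label{comb} Let the finitely presented group $G$ be the fundamental group of a finite connected graph of groups with infinite finitely generated edge groups. Suppose each vertex group either
\begin{enumerate}
\item[(a)] is finitely presented, 1-ended and semistable at $\infty$, or
\item[(b)] contains an adjacent edge group with finite index greater than 1.
\end{enumerate}
Then $G$ is 1-ended and semistable at $\infty$.
\end{theorem}

We do not settle the general semistability problem, nor every group of the form (\ref{pres}). Theorem \ref{depth} applies when the process of taking preimages terminates, and Theorem \ref{main} applies when the process of taking images does. The case in which neither terminates remains open.

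Section \ref{prelim} collects preliminaries, and Theorem \ref{comb} is proved in \S\ref{FI}. The accessibility argument is in \S\ref{stab}, and Theorem \ref{key} is proved in \S\ref{PK}. The Main Theorem and its corollary follow in \S\ref{PM}.

\section{Semistability and End Preliminaries}\label{prelim}

If $C$ is a finite subcomplex of a locally finite complex $X$, then $X\ominus C$ denotes the union of the closed cells that miss $C$. These subcomplexes are cofinal with the complements of compact sets.

\begin{theorem}\label{ML} (Theorem 16.1.2, \cite{G}) Let $X$ be 1-ended and $r$ a proper edge path ray. Then $X$ is semistable at $\infty$ if and only if for each finite $C$ there is a finite $D\supset C$ such that the image of $\pi_1(X\ominus E,r)\to\pi_1(X\ominus C,r)$ is the same for all finite $E\supset D$.
\end{theorem}

Say that $D\supset C$ {\it controls} $C$ if the following holds. Whenever a covering of $X\ominus C$ has a section outside some finite subcomplex, it has a section over $X\ominus D$ that agrees with the given one outside a finite subcomplex.

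\begin{lemma}\label{control} A 1-ended complex is semistable at $\infty$ if and only if every finite $C$ is controlled by some finite $D$.
\end{lemma}

\begin{proof} Enlarging $D$ and $E\supset D$, we may assume $X\ominus D$ and $X\ominus E$ are connected. If their fundamental groups have the same image in $\pi_1(X\ominus C,r)$, then sections extend from $X\ominus E$ to $X\ominus D$ by the lifting criterion. Conversely, suppose $D$ controls $C$. Apply the definition to the covering that corresponds to the image of $\pi_1(X\ominus E,r)$. The resulting section shows that the image of $\pi_1(X\ominus D,r)$ is no larger.
\end{proof}

\begin{theorem}\label{oneend} (Theorem 3.1, \cite{Near}) An ascending HNN-extension of an infinite finitely generated group is 1-ended.
\end{theorem}

A {\it $\Pi$-labeling} of a complex assigns to each directed edge $e$ an element $a(e)$ of the group $\Pi$, with opposite edges given inverse elements. For an edge path $\gamma$, let $a(\gamma)$ be the product of its labels. The labeling is {\it flat} if $a(\gamma)=1$ whenever $\gamma$ bounds a 2-cell. Its {\it support} is the set of edges with non-trivial label.

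Actions on trees are without inversions. Two functions are {\it almost equal} if they differ at finitely many points.

\begin{theorem}\label{AST} (Theorem III.8.5, \cite{DD}) Suppose a group $L$ acts on a set $\mathcal E$ with finite stabilizers, and $V$ is an $L$-invariant almost equality class of functions $\mathcal E\to\{0,1\}$. Then $V$ is the vertex set of an $L$-tree with finite edge stabilizers.
\end{theorem}

We use the dimension of modules over the group von Neumann algebra $\mathcal N(H)$ (Chapter 6, \cite{Luck}). It is additive on short exact sequences, and is positive on non-zero submodules of projective modules. For a subgroup $S$ of $H$, the module $\mathcal N(H)\otimes_{\mathbb CH}\mathbb C[H/S]$ has dimension $1/|S|$, where $1/\infty=0$.

\section{Edge Groups of Finite Index}\label{FI}

\begin{proof} (of Theorem \ref{comb}) The vertex groups are finitely generated, because $G$ and the edge groups are. Form a graph of spaces, using presentation complexes for the vertex groups of type (a), and finite wedges of circles for the other vertex groups and the edge groups. Attach finitely many 2-cells to make the fundamental group $G$, and let $X$ be the universal cover. Let $T$ be the Bass--Serre tree. Each vertex $v$ of $T$ gives an infinite connected {\it sheet} $X_v\subset X$. Each edge $\epsilon$ gives a strip $X_\epsilon\times[0,1]$, where $X_\epsilon$ is an infinite connected graph. Every edge of $X$ lies in a sheet or crosses a strip.

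An edge from $v$ to $w$ in $T$ is an {\it exit} of $v$ if its stabilizer has finite index in $G_v$. A vertex of type (b) has at least two exits. By cocompactness there is a number $\rho$ such that each exit gives a map $X_v^{(1)}\to X_w^{(1)}$, homotopic in $X$ to the inclusion, under which each vertex and edge sweeps out a subcomplex within distance $\rho$ of itself. These maps are proper.

Fix a finite $C$. Let $T_0$ be a finite subtree containing every vertex whose sheet comes within $\rho+1$ of $C$. For each $v$ of type (b) choose a {\it route}. This is a non-backtracking path of exits from $v$ that is infinite or stops at a vertex of type (a). Since two exits are always available, we may require that the route move away from $T_0$ if $v\notin T_0$. For each $w$ of type (a), choose $D_w\subset X_w$ controlling $C\cap X_w$ in $X_w$. If $X_w$ misses $C$, we take $D_w=\emptyset$, as $X_w$ is simply connected and 1-ended.

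A vertex or edge of $X_w$, with $w$ of type (a), is {\it good} if it misses $D_w$. A vertex or edge of $X_v$, with $v$ of type (b), is good if two conditions hold: the homotopy along the route keeps it in $X\ominus C$, and, if the route stops at $w$, its final image misses $D_w$. Everything in $X_v$ is good when $v\notin T_0$. When $v\in T_0$ there are only finitely many exceptions, since a route has only finitely many vertices in $T_0$.

Now let $\sigma_\infty$ be a section, over $X\ominus E$, of a covering of $X\ominus C$. We define a section $\sigma$ over the good part of each sheet. On a sheet of type (a), use the choice of $D_w$. On a sheet of type (b), lift the homotopy along its route backwards. Start from $\sigma$ on the last sheet of a finite route, or from $\sigma_\infty$ on a sheet far along an infinite route.

In each sheet, $\sigma=\sigma_\infty$ at all but finitely many vertices. Let $T_1\supset T_0$ be a finite subtree containing every vertex whose sheet comes within $\rho+1$ of $E$. Routes that start outside $T_1$ never enter it, so $\sigma=\sigma_\infty$ on the sheets outside $T_1$. Hence $\sigma=\sigma_\infty$ at all but finitely many vertices of $X$.

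It remains to extend $\sigma$ over the edges that cross strips. Call a square of a strip {\it bad} if it meets $C$, or if it has a vertex or sheet edge that is not good. There are finitely many bad squares. If $\sigma$ extends over one crossing edge of a square that is not bad, then it extends over the other. It also extends over all but finitely many crossing edges, because $\sigma_\infty$ does. Delete from each $X_\epsilon$ the edges corresponding to bad squares. Then $\sigma$ extends over every crossing edge belonging to an infinite component of what remains. This omits a finite set of crossing edges that does not depend on the covering or on $\sigma_\infty$. So some finite $D$ controls $C$.

When $C=\emptyset$ the construction gives $D=\emptyset$. Applied to the covering $X\times\{0,1\}$, this says that $X$ is 1-ended. Lemma \ref{control} finishes the proof.
\end{proof}

\section{Splittings over Finite Groups Stabilize}\label{stab}

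In this section and the next, $H$ is an infinite group, $F$ is free of finite rank $k$, and $q:F\to H$ is an epimorphism with kernel $N$.

Fix an integer $M\geq1$. A {\it model} $(L,T)$ consists of epimorphisms $F\to L\to H$ with composite $q$, and a cocompact action of $L$ on a tree $T$, such that:
\begin{enumerate}
\item[(i)] the edge stabilizers have order at most $M$, and
\item[(ii)] the kernel $K_L$ of $L\to H$ acts freely on $T$.
\end{enumerate}
So $K_L$ is a free group. The model is {\it defective} if $K_L\ne1$. It {\it kills} $R\subset N$ if $R$ has trivial image in $L$.

\begin{theorem}\label{hopf} There is a finite set $R\subset N$ that is killed by no defective model.
\end{theorem}

For any cocompact action on a tree with finite edge stabilizers, set
$$c(L,T)=\sum_e\frac1{|L_e|}-\sum_v\frac1{|L_v|},$$
where the sums run over representatives of the orbits of edges and vertices.

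\begin{lemma}\label{values} Suppose the action is minimal, $T$ is not a point, and the edge stabilizers have order at most $M$. Then $c(L,T)$ is a finite sum of terms $(\frac12-\frac1d)\frac1n$ with $3\le d\le\infty$ and $1\le n\le M$. It is $0$ if $T$ is a line, and at least $1/(6M)$ otherwise.
\end{lemma}

\begin{proof} Let $d_v$ be the valence of $v$, and let $s_v$ be the sum of $1/|L_e|$ over the $L_v$-orbits of edges at $v$. Then $1/|L_v|=s_v/d_v$, so $c(L,T)=\sum_v(\frac12-\frac1{d_v})s_v$. By minimality, $d_v\geq2$ for all $v$.
\end{proof}

\begin{lemma}\label{mono} Let $(L,T)$ and $(L',T')$ be models. Suppose $F\to L'$ factors through $L$, and each vertex stabilizer of $T$ fixes a vertex of $T'$. Then $c(L,T)\geq c(L',T')$. The inequality is strict if $H_1(K_L;\mathbb C)\to H_1(K_{L'};\mathbb C)$ is not injective.
\end{lemma}

\begin{proof} There is an equivariant map $T\to T'$ taking vertices to vertices and edges to edge paths. It descends to an $H$-map of graphs $K_L\backslash T\to K_{L'}\backslash T'$, which induces the epimorphism $K_L\to K_{L'}$ on fundamental groups. The stabilizers in these graphs are isomorphic to those in the trees. Let $C_*$ and $C'_*$ be their chain complexes over $\mathbb C$. The mapping cone gives an exact sequence
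$$C_1\xrightarrow{\ u\ }C_0\oplus C_1'\longrightarrow C_0'\longrightarrow0,$$
in which $\ker u$ is the kernel of $H_1(K_L;\mathbb C)\to H_1(K_{L'};\mathbb C)$. Tensoring with $\mathcal N(H)$ preserves this exactness, so
$$c(L,T)-c(L',T')=\dim\ker(1\otimes u)\geq0.$$
As $C_1$ is projective, it embeds in the projective module $\mathcal N(H)\otimes C_1$. So the dimension is positive if $\ker u\ne0$.
\end{proof}

In particular, passing to a minimal subtree does not change $c$ for a model. Comparison with the action of $F$ on its Cayley tree gives $0\le c(L,T)\le k-1$. Thus the sum in Lemma \ref{values} has at most $6M(k-1)$ terms. The possible terms form finitely many increasing sequences together with their limits. Hence:

\medskip

\noindent$(\ast)$ {\it The set of values of $c$ on models is well-ordered.}

\begin{proof} (of Theorem \ref{hopf}) Suppose every finite $R\subset N$ is killed by a defective model. Let $c(R)$ be the supremum of $c$ over such models. Set $c^*=\inf_Rc(R)$ and $\eta=1/(12M)$, and choose $R_0$ with $c(R_0)<c^*+\eta$. Call a model {\it large} if it is defective, kills $R_0$, and has $c>c^*-\eta$. Every finite subset of $N$ is killed by a large model. By $(\ast)$ there is a large model $(L,T)$ with the least value of $c$.

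The group $L$ is the fundamental group of a finite graph of groups with finite edge groups, so its vertex groups $L_v$ are finitely generated. Write each infinite $L_v$ as a direct limit of finitely presented groups under epimorphisms. Going far enough along these systems, we obtain finitely presented groups $L^0_v$ mapping onto $L_v$, with the following properties:
\begin{enumerate}
\item[1.] $L^0_v=L_v$ if $L_v$ is finite.
\item[2.] The edge group inclusions lift to the $L^0_v$, giving a graph of groups with fundamental group $L^0$.
\item[3.] The map $F\to L$ lifts to an epimorphism $F\to L^0$ that kills $R_0$.
\end{enumerate}
Since $L^0$ is finitely presented, $\ker(F\to L^0)$ is the normal closure of a finite set $R_1\subset N$. Choose $r\in N$ mapping to a basis element of the free group $K_L$. Let $(L',T')$ be a large model killing $R_1\cup\{r\}$. Then $L^0$ maps onto $L'$.

Let $L'_v$ be the image of $L_v^0$ in $L'$. Since $L_v$ embeds in $H$, there is an epimorphism $L'_v\to L_v$ with kernel $L'_v\cap K_{L'}$. Let $L''$ be the fundamental group of our graph of groups with $L_v'$ in place of $L_v$. It is a quotient of $L^0$, and it maps onto both $L$ and $L'$.

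Let $T_v\subset T'$ be a minimal $L'_v$-invariant subtree. The edge groups adjacent to $v$ are finite, so they fix vertices of $T_v$. We may therefore refine each vertex $v$ by the splitting $T_v$, obtaining an $L''$-tree $T''$. Its vertex stabilizers embed in vertex stabilizers of $T'$, and hence in $H$. So $(L'',T'')$ is a model. It kills $R_0$, and it is defective because $L''$ maps onto $L$. Moreover,
$$c(L'',T'')-c(L,T)=\sum_v\Big(c(L'_v,T_v)+\frac1{|L_v|}\Big).$$

If $T_v$ is a point, then $L'_v\cong L_v$ and the term at $v$ is $0$. Otherwise $L_v$ is infinite, by property 1. If $T_v$ is a line, then $L'_v$ is 2-ended. The kernel of $L'_v\to L_v$ is then finite, and so is trivial because $K_{L'}$ is free. Again the term is $0$. In the remaining case the term is at least $2\eta$, by Lemma \ref{values}. That would give $c(L'',T'')>c^*+\eta>c(R_0)$, which is impossible.

Hence $L''\cong L$ and $c(L'',T'')=c(L,T)$. The element $r$ is non-zero in $H_1(K_{L''};\mathbb C)$ and is trivial in $L'$. Lemma \ref{mono} gives $c(L',T')<c(L,T)$, contrary to the choice of $(L,T)$.
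\end{proof}

\section{The Proof of Theorem \ref{key}}\label{PK}

For a set $S$ of vertices of $\Lambda$, let $\Pi_S$ be the subgroup generated by the $\Pi_i$ with $i\in S$. It is a retract of $\Pi_\Lambda$. The {\it star} $St(i)$ consists of $i$ and the set $Lk(i)$ of its neighbors. An element of $\Pi_\Lambda$ is {\it local} if it is conjugate into some $\Pi_{St(i)}$.

\begin{lemma}\label{local} For each $m\geq1$ there is a finite set $R\subset N$ with the following property. Suppose $H$ acts on a graph $\Lambda$ of valence at most $m$, freely on vertices, and $\Pi$ is countable. If $\psi:F\to\Pi_\Lambda\rtimes H$ lifts $q$ and kills $R$, then $\psi(N)$ contains no non-trivial local element.
\end{lemma}

\begin{proof} Let $\Gamma$ be the Cayley graph of $H$ for the basis of $F$. For finite $R\subset N$, form $Y_R$ by attaching to $\Gamma$ a 2-cell for each element of $R$ at each vertex. Let $b(R)$ be the first $\ell^2$-Betti number of the $H$-complex $Y_R$, and set
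$$\beta=\inf_Rb(R),\qquad \varepsilon=\tfrac12(m+1)^{-3}.$$
We choose $R$ so that all random covers of $Y_R$ have first $\ell^2$-Betti number less than $\beta+\varepsilon$. From a local element we then build one for which this number is at least $\beta+\varepsilon$.

\medskip

\noindent{\bf Random covers.} Let $H$ act by translation on $\Omega=[0,1]^H$ with the product measure. Let $Y$ be a connected free $H$-complex with $n_0$ orbits of vertices, $n_1$ orbits of edges and finitely many orbits of 2-cells. Let $Q$ be a countable group. A {\it random labeling} of $Y$ is a measurable family $a_\omega$, $\omega\in\Omega$, of flat $Q$-labelings with $a_{h\omega}(he)=a_\omega(e)$. Each $a_\omega$ defines a $Q$-cover $Y_\omega\to Y$ with edge set $E(Y)\times Q$.

The $\ell^2$-chain complexes of the $Y_\omega$ together form a complex of finitely generated Hilbert modules over the finite von Neumann algebra $(L^\infty(\Omega)\rtimes H)\,\bar\otimes\,\mathcal N(Q)$. Concretely, consider a measurable $H$-equivariant family of closed $Q$-invariant spaces of 1-chains, with orthogonal projections $p_\omega$. Its dimension is
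$$\sum_e\int_\Omega\langle p_\omega(e,1),(e,1)\rangle\,d\omega,$$
where $e$ runs over representatives of the edge orbits. This dimension is monotone and subadditive, and rank plus nullity is the dimension of the domain. The components of $Y_\omega$ are infinite, so $\partial_1$ has dense image, and the first $\ell^2$-Betti number is
$$b(Y,a)=n_1-n_0-{\rm rank}\,\partial_2.$$
It is computed from the finite complex $H\backslash Y$ with coefficients in a unitary representation of its fundamental group. So it is invariant under $H$-homotopy equivalences that respect the covers. For trivial $Q$ it is the usual $\ell^2$-Betti number.

\medskip

\noindent{\bf The choice of $R$.} Choose $R_1$ with $b(R_1)<\beta+\varepsilon$, and let $\Delta=\partial_2\partial_2^*$ on the 1-chains of $Y_{R_1}$. Let $\kappa>0$ bound the norm of this operator on $Y_{R_1}$ and on all its covers. As $j\to\infty$, the trace of $(1-\Delta/\kappa)^j$ decreases to $\dim\ker\Delta=b(R_1)+1$. Fix $j$ for which this trace is less than $\beta+1+\varepsilon$.

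The trace depends only on a ball of some radius $\rho$ in $Y_{R_1}$. Let $R$ consist of $R_1$ and all elements of $N$ of length at most $2\rho+1$. Balls of radius $\rho$ lift isomorphically to every cover of $Y_R$. So for any random labeling of $Y_R$, the operator $\Delta$ defined by the $R_1$-cells of the covers gives the same trace. That trace bounds the dimension of its kernel. Therefore
\begin{equation}\label{upper}
b(Y_R,a)<\beta+\varepsilon\quad\hbox{for every random labeling $a$ of }Y_R.
\end{equation}

\noindent{\bf A subdivision.} Suppose that $\psi$ kills $R$, and that $\psi(w)=gyg^{-1}$, where $w\in N$, $g\in\Pi_\Lambda$, $S=St(i_0)$ and $1\ne y\in\Pi_S$. For a basis element $s$ of $F$, write $\psi(s)=(g_s,q(s))$. Label the $s$-edge of $\Gamma$ at $h$ by $h\cdot g_s$. This is a flat $H$-equivariant $\Pi_\Lambda$-labeling of $Y_R$, and the loop at $1$ spelling $w$ has label $\psi(w)$.

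Call the elements of the groups $\Pi_i$ {\it letters}. The group $\Pi_\Lambda$ is presented by the multiplication tables of the $\Pi_i$ and the commutators of letters at adjacent vertices. Make the following changes, equivariantly.
\begin{enumerate}
\item[1.] Subdivide the edges so that each is labeled by a letter.
\item[2.] Replace each 2-cell by a van Kampen diagram for its boundary label. Attach it along a collar (the mapping cylinder of its boundary map) whose transverse edges have label 1.
\item[3.] At the vertex $1$, attach an arc spelling $g$ that ends in a new loop $\lambda$, which spells $y$ in letters from $S$. Attach a collared van Kampen diagram along the closed path $w\cdot g\lambda^{-1}g^{-1}$.
\end{enumerate}
None of these changes the $H$-homotopy type. We obtain a free cocompact $H$-complex $Y$ with a flat equivariant labeling $a$ by letters. The non-trivial letters on the boundary of any one 2-cell belong to equal or adjacent vertices of $\Lambda$.

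For a subgraph $U$ of $Y$, let $\mathcal Z(U)$ be the closed span of its finite cycles. Attaching finitely many more orbits of 2-cells to $Y$ gives a complex $H$-homotopy equivalent to some $Y_{R'}$. The ranks of the resulting boundary maps increase to $\dim\mathcal Z(Y^{(1)})$. Hence
\begin{equation}\label{beta}
n_1-n_0-\dim\mathcal Z(Y^{(1)})\geq\beta.
\end{equation}

\noindent{\bf A random labeling.} Let $I_\omega$ be the set of $h\in H$ such that $\omega(h)<\omega(h')$ for every $h'\ne h$ with $d_\Lambda(hi_0,h'i_0)\le3$. Since the action on vertices is free, the probability $p$ that $1\in I_\omega$ is at least $(m+1)^{-3}=2\varepsilon$. The sets $hS$, $h\in I_\omega$, are at distance at least 2 from one another. So with $Q=\Pi_S$ there is a homomorphism $\pi_\omega:\Pi_\Lambda\to Q$ that is translation by $h^{-1}$ on $\Pi_{hS}$ for $h\in I_\omega$, and is trivial on all other vertex groups. Then $a_\omega=\pi_\omega a$ is a random labeling of $Y$.

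Let $E_h$ be the set of edges labeled by non-trivial letters from $hS$. It is finite, again because the action on vertices is free. Let $U_h$ be the finite graph consisting of $h\lambda$, $E_h$, and the boundaries of all 2-cells with an edge in $E_h$. The non-trivial letters on $U_h$ belong to vertices within distance 1 of $hS$. So if $h,h'\in I_\omega$ are distinct, $U_h$ contains no edge of $E_{h'}$.

Let $O_\omega$ be $Y^{(1)}$ with the edges of $\bigcup_{h\in I_\omega}E_h$ removed, and let $U^0_h$ be $U_h$ with $E_h$ removed. Then $a_\omega=1$ on $O_\omega$, and $U_h^0\subset O_\omega$ for $h\in I_\omega$. Write $z(U)$ for the first Betti number of a finite graph $U$, and set $\delta=z(U_h)-z(U^0_h)$, which does not depend on $h$.

\medskip

\noindent{\bf The lower bound.} Consider an equivariant family of $Q$-invariant spaces of chains over the $U_h$, $h\in I_\omega$, each of $\mathcal N(Q)$-dimension $d$. Their external direct sum has dimension $pd$. So their closed span has dimension at most $pd$, with equality if they are mutually orthogonal.

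We first apply this in $Y$ itself. Restricting chains to $\bigcup_{h\in I_\omega}E_h$ kills $\mathcal Z(O_\omega)$. For $h\in I_\omega$ it maps $\mathcal Z(U_h)$ onto a $\delta$-dimensional space of chains supported on $E_h$, and these spaces are mutually orthogonal. Hence
\begin{equation}\label{untw}
\dim\mathcal Z(Y^{(1)})\geq\dim\mathcal Z(O_\omega)+p\delta.
\end{equation}

Now work in $Y_\omega$, and let $h\in I_\omega$. The $\ell^2$-cycles of the preimage of $U_h$ have $\mathcal N(Q)$-dimension
$$\#E(U_h)-\#V(U_h)+\sum_U\frac1{|Q_U|}.$$
Here $U$ runs over the components of $U_h$, and $Q_U$ is the group of labels of the loops at a vertex of $U$. Since $a_\omega(h\lambda)=y\ne1$, some $Q_U$ is non-trivial. So this dimension is at most $z(U_h)-\frac12$. These cycles include $\mathcal Z(U_h^0)\otimes\ell^2Q$, which has dimension $z(U^0_h)$ and lies in $\mathcal Z(O_\omega)\otimes\ell^2Q$. Its orthogonal complement among them therefore has dimension at most $\delta-\frac12$.

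The boundary of each 2-cell of $Y$ lies in $O_\omega$ or in some $U_h$ with $h\in I_\omega$. Consequently, for the covers $Y_\omega$,
$${\rm rank}\,\partial_2\le\dim\mathcal Z(O_\omega)+p(\delta-\tfrac12)\le\dim\mathcal Z(Y^{(1)})-\tfrac p2,$$
by (\ref{untw}). Now (\ref{beta}) shows that the first $\ell^2$-Betti number of this random cover is at least $\beta+p/2\geq\beta+\varepsilon$. As $Y$ is $H$-homotopy equivalent to $Y_R$, this contradicts (\ref{upper}).
\end{proof}

\begin{lemma}\label{tree} Suppose $H$ acts on $\Lambda$, freely on vertices, and $L$ is a finitely generated subgroup of $\Pi_\Lambda\rtimes H$. If $L\cap\Pi_\Lambda$ contains no non-trivial local element, then $L$ acts cocompactly on a tree, with finite edge stabilizers, so that $L\cap\Pi_\Lambda$ acts freely.
\end{lemma}

\begin{proof} For each vertex $i$, let $T_i$ be the Bass--Serre tree of
$$\Pi_\Lambda=\Pi_{St(i)}*_{\Pi_{Lk(i)}}\Pi_{\Lambda-i},$$
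and let $o_i$ be the vertex corresponding to $\Pi_{\Lambda-i}$. The group $\Pi_\Lambda\rtimes H$ acts on the disjoint union of these trees, with $ho_i=o_{hi}$ for $h\in H$. Let $\mathcal E$ be the set of directed edges of this forest. An element fixing an edge of $T_i$ has $H$-coordinate fixing $i$. So it lies in $\Pi_\Lambda$, and it is local. Thus $L$ acts freely on $\mathcal E$.

Let $f:\mathcal E\to\{0,1\}$ be the characteristic function of the edges that point toward the $o_i$. It is fixed by $H$. For $g\in\Pi_\Lambda$, the functions $f$ and $gf$ differ at $2\sum_id(o_i,go_i)$ points. This number is finite, since $g$ fixes $o_i$ unless a letter from $i$ occurs in $g$. By Theorem \ref{AST}, the almost equality class of $f$ is the vertex set of an $L$-tree with finite edge stabilizers. As $L$ is finitely generated, there is a cocompact invariant subtree.

Suppose $1\ne y\in L\cap\Pi_\Lambda$ fixes a vertex. Then the number of points where $y^jf$ differs from $f$ is bounded independently of $j$. So $y$ fixes a vertex of every $T_i$. Choose a minimal finite set $S$ such that $y$ is conjugate into $\Pi_S$, and choose $i\in S$. Since $y$ is not local, it is conjugate into $\Pi_{\Lambda-i}$. Retracting to $\Pi_S$ shows that $y$ is conjugate into $\Pi_{S-i}$, a contradiction.
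\end{proof}

\begin{proof} (of Theorem \ref{key}) Choose an epimorphism $F\to P$, and let $q$ be its composite with $P\to H$. Let $\psi_n$ be its composite with $\psi\phi^n$. Then $\psi_n$ has image in $\Pi_\Lambda\rtimes\bar\phi^n(H)$. Identify this group with $\Pi_\Lambda\rtimes H$, where $H$ now acts on $\Lambda$ through the monomorphism $\bar\phi^n$. The action on vertices is still free, $\psi_n$ lifts $q$, and $\psi_n(N)=\psi_n(F)\cap\Pi_\Lambda$.

Each finite subset of $N$ is killed by $\psi_n$ for all large $n$. The set $R$ of Lemma \ref{local} depends only on $q$ and the bound on the valence. So Lemmas \ref{local} and \ref{tree} give $n_0$ and a tree $T$ on which $\psi_{n_0}(F)$ acts, with $\psi_{n_0}(N)$ acting freely and with edge stabilizers of order at most some $M$.

For $n\geq n_0$ we have $\psi_n(F)\subset\psi_{n_0}(F)$ and $\psi_n(N)\subset\psi_{n_0}(N)$. So $\psi_n(F)$, acting on a minimal subtree of $T$, is a model for this same $M$. For large $n$ it kills the finite set of Theorem \ref{hopf}, and then $\psi_n(N)=1$.
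\end{proof}

\section{The Proof of the Main Theorem}\label{PM}

If $H$ is finite, then $G$ is 2-ended and is semistable at $\infty$. So assume $H$ is infinite. Let $\langle\mathcal A:\mathcal R\rangle$ be a finite presentation of $P$, and lift $\phi$ to an endomorphism of $F=F(\mathcal A)$, also called $\phi$. Then (\ref{pres}) presents $G$. Let $N=\ker(F\to H)$. Let $Y$ be the Cayley graph of $H$ with a 2-cell for each element of $\mathcal R$ attached at each vertex.

\begin{lemma}\label{label} Let $a$ be a flat $\Pi$-labeling of $Y$ with finite support, where $\Pi$ is countable. Then for all large $n$, every loop $\gamma$ in $Y$ that spells a word $\phi^n(w)$ with $w\in N$ has $a(\gamma)=1$.
\end{lemma}

\begin{proof} Let $K$ be a finite subcomplex containing the support of $a$ and every 2-cell with an edge in the support. Let $\Lambda$ have vertex set $H$, with distinct $h$ and $h'$ adjacent when $hK$ meets $h'K$. This graph has bounded valence, and $H$ acts freely on its vertices. Define
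$$\bar a(e)=\prod_{h\in H}a(h^{-1}e)_h\in\Pi_\Lambda,$$
where $x_h$ denotes the copy of $x\in\Pi$ in $\Pi_h$. If the factor at $h$ is non-trivial, then $hK$ contains $e$ and every 2-cell containing $e$. So the product is finite, and the vertices of $\Lambda$ involved in any one edge or 2-cell are pairwise adjacent. The label of the boundary of a 2-cell can thus be computed one coordinate at a time, and is trivial.

Hence $\bar a$ is a flat $H$-equivariant labeling. It defines a homomorphism $\psi:P\to\Pi_\Lambda\rtimes H$, which sends a word to the label and the end point of the path it spells from $1$. By Theorem \ref{key}, for large $n$ the loops in question have $\bar a(\gamma)=1$. Retracting to the copy of $\Pi$ at the vertex $1$ gives $a(\gamma)=1$.
\end{proof}

\begin{proof} (of Theorem \ref{main}) Let $X$ be the Cayley 2-complex of (\ref{pres}). It is 1-ended by Theorem \ref{oneend}. The {\it level} of a vertex is its exponent sum in $t$. Each coset $gH$ spans a copy of $Y$ in a single level, which we call a {\it sheet}.

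For a vertex $v$, let $r_v$ be the ray $v,vt,vt^2,\ldots$, and let $r=r_1$. A conjugation cell pushes the edge at $v$ with letter $x\in\mathcal A$ up to the path at $vt$ spelling $\phi(x)$. This defines a proper map $\theta$ from the 1-skeleton of each sheet to a sheet in the next level. Pushing an $\mathcal A$-edge up repeatedly sweeps out an infinite strip. Only finitely many of the rays and strips that start in a given level meet a given finite subcomplex.

Let $X_{\geq b}$ be the subcomplex spanned by the vertices of level at least $b$. It is connected, since every $r_v$ eventually meets a sheet that meets $r$. It is also simply connected. Indeed, a loop can be pushed up into a single sheet, where it spells some $w\in N$. Pushing further gives $\phi^n(w)$, which for large $n$ is trivial in $P$ and so contracts in its sheet.

Let $C$ be a finite subcomplex. After translating by a power of $t$, assume it lies strictly between levels $0$ and $b$. Let $Z$ be the component of $X\ominus C$ that contains $X_{\geq b}$, and let $\Pi=\pi_1(Z,t^b)$. Every sheet of level at most $0$ contains a vertex $v$ such that $r_v$ misses $C$, so all these sheets lie in $Z$.

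\medskip

\noindent{\bf A labeling of $Z$.} Choose paths $\tau_v$ in $Z$ from $t^b$ to each vertex $v$, as follows. If $r_v$ misses $C$, travel in $X_{\geq b}$ to $r_v$ and then down $r_v$. For the other vertices of non-negative level, choose $\tau_v$ arbitrarily. For the other vertices of negative level, follow $\tau_{vt}$ by the edge down to $v$. For an edge $e$ from $v$ to $w$, set $a(e)=[\tau_ve\tau_w^{-1}]\in\Pi$.

This is a flat labeling, and the label of a loop at $t^b$ is its homotopy class. The label is trivial on $t$-edges below level $0$, on the rays $r_v$ that miss $C$, and on each $\mathcal A$-edge whose strip misses $C$. Hence:
\begin{enumerate}
\item[1.] For each $n$, only finitely many edges of $Z\cap X_{\geq-n}$ have non-trivial label.
\item[2.] If $\gamma$ is a path in a sheet of negative level, then $a(\gamma)=a(\theta\gamma)$.
\end{enumerate}
Apply Lemma \ref{label} to the finitely many sheets of level $0$ that meet the support of $a$. By property 2, there is $n_0$ such that every loop in a sheet of level at most $-n_0$ has trivial label.

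For vertices $v$ and $w$ of such a sheet, let $a(v,w)$ be the common label of the paths from $v$ to $w$ in that sheet. By property 1, $a(v,w)$ is constant as either variable ranges over a small enough neighborhood of an end of the sheet. So we may allow $v$ and $w$ to be ends. For $n\geq n_0$, let $J_n\subset\Pi$ be the set of all $a(\xi,\xi')$, where $\xi$ and $\xi'$ are ends of a common sheet of level $-n$.

Each $J_n$ is finite, by property 1, since a simple path crosses each edge at most once. As $\theta$ is proper, it takes ends to ends, so property 2 gives $J_{n+1}\subset J_n$. Choose $n_1\geq n_0$ with $J_n=J_{n_1}$ for all $n\geq n_1$. Let $J$ be the subgroup of $\Pi$ generated by $J_{n_1}$.

\medskip

\noindent{\bf Claim 1.} {\it For every finite $E\supset C$, the image of $\pi_1(X\ominus E,r)$ in $\Pi$ contains $J$.}

\medskip

Choose $n\geq n_1$ and $b'\geq b$ so that $E$ lies strictly between levels $-n$ and $b'$. Let $\xi$ and $\xi'$ be ends of a sheet of level $-n$. Choose vertices $v$ and $v'$ near them such that $a(v,v')=a(\xi,\xi')$ and the rays $r_v$ and $r_{v'}$ miss $E$. Start on $r$, travel in $X_{\geq b'}$ to $r_v$, and go down to $v$. Cross the sheet to $v'$, go up $r_{v'}$, and return in $X_{\geq b'}$. This loop misses $E$ and has label $a(\xi,\xi')$.

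\medskip

\noindent{\bf Claim 2.} {\it There is a finite $D\supset C$ such that the image of $\pi_1(X\ominus D,r)$ in $\Pi$ lies in $J$.}

\medskip

We assign a right coset $\sigma(v)$ of $J$ to each vertex $v$ of $Z$. If $v$ has level at most $-n_1$, set $\sigma(v)=Ja(\xi,v)$, where $\xi$ is any end of the sheet of $v$. The choice of $\xi$ does not matter, by the definition of $J$. For all other $v$, set $\sigma(v)=J$. We check that
\begin{equation}\label{par}
\sigma(w)=\sigma(v)a(e)
\end{equation}
for all but finitely many edges $e$, where $e$ runs from $v$ to $w$.

Equation (\ref{par}) is clear in the sheets of level at most $-n_1$. It holds for the $t$-edges between such sheets, since their labels are trivial and $a(\xi,v)=a(\theta\xi,vt)$. In level $-n_1$, all but finitely many vertices are joined to an end of their sheet by a ray that avoids the support of $a$. So $\sigma=J$ at all but finitely many vertices of $Z\cap X_{\geq-n_1}$. By property 1, (\ref{par}) holds for all but finitely many edges there.

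Let $D$ contain $C$ and the exceptional edges. If $\gamma$ is a loop in $X\ominus D$ based far out on $r$, then (\ref{par}) gives $J=Ja(\gamma)$. This proves Claim 2.

\medskip

The two claims show that $\pi_1(X\ominus E,r)$ has image $J$ for every finite $E\supset D$. By Theorem \ref{ML}, $G$ is semistable at $\infty$. If $H$ is 1-ended, then $J$ is trivial. Enlarging $D$ so that $X\ominus D$ is connected, we see that every loop in $X\ominus D$ contracts in $X\ominus C$. So $G$ is simply connected at $\infty$.
\end{proof}

\begin{proof} (of Corollary \ref{sigma}) Let $X$ be the Cayley 2-complex of any finite presentation of $G$. For a non-zero homomorphism $\chi:G\to\mathbb R$, let $X_{\geq d}$ be spanned by the vertices with $\chi\geq d$. Then $[\chi]\in\Sigma^2(G)$ means that for some $c\geq0$, the inclusion $X_{\geq0}\to X_{\geq-c}$ is trivial on $\pi_0$ and $\pi_1$.

The set $\Sigma^2(G)$ is open in the sphere of such classes \cite{Renz}, so we may assume that $\chi(G)=\mathbb Z$. Since $[\chi]\in\Sigma^1(G)$, the group $G$ is an ascending HNN-extension of a finitely generated subgroup of $\ker\chi$, with $\chi(t)=1$ \cite{BNS}. Thus $G$ has a presentation (\ref{pres}) in which $\chi$ is the level. We use this presentation to define $X$, and take $c$ to be an integer.

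For each $w\in\mathcal R$, the loop at $1$ spelling $\phi^{c+1}(w)$ contracts between levels $-c$ and $j$, for some $j$ that we may take independent of $w$. Label each edge of level $i\le j$ with letter $x\in\mathcal A$ by $\phi^{j-i}(x)\in F(\mathcal A)$, and label the $t$-edges by $1$. The conjugation cells have trivial label, and an $\mathcal R$-cell of level $i$ has its label in $\phi^{j-i}(\mathcal R)$. So $\phi^{j+c+1}(w)$ lies in the normal closure of $\mathcal R\cup\phi(\mathcal R)\cup\cdots\cup\phi^{j+c}(\mathcal R)$.

Hence $\phi$ induces an endomorphism of the finitely presented group
$$P=\langle\mathcal A:\phi^i(\mathcal R),\ 0\le i\le j+c\rangle,$$
and $G$ is its mapping torus. Theorem \ref{main} shows that $G$ is semistable at $\infty$, and so $H^2(G,\mathbb ZG)$ is free abelian (\S16.5, \cite{G}).
\end{proof}

Conversely, the subcomplexes $X_{\geq b}$ in the proof of Theorem \ref{main} are simply connected. So the groups of the Main Theorem are exactly the finitely presented groups with $\Sigma^2(G)\ne\emptyset$.

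\end{document}
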